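# Irreducible components of arbitrary Hitchin fibres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible components of every fibre of the Hitchin fibration, for every connected complex reductive group and every compact Riemann surface of genus at least two. A component is determined by a nilpotent orbit and a homotopy class of smooth sections, subject to finitely many inequalities coming from Lusztig–Spaltenstein induction. This extends Branco's determination of the components over ribbons for the special linear, orthogonal and symplectic groups. As an application, we list the components of the symplectic fibre over any multiple of a smooth spectral curve.

## Introduction

Let $\Sigma$ be a compact Riemann surface of genus $g\ge2$ with canonical bundle $K$, and let $G$ be a connected complex reductive group. A $G$-Higgs bundle is a holomorphic principal bundle $E$ with a section $\Phi$ of $E(\mathfrak g)\otimes K$. Evaluating invariant polynomials on $\Phi$ gives its *characteristic*. This defines the Hitchin map $h:\mathcal M(G)\to\mathcal A(G)$ on the moduli space of semistable Higgs bundles [Hi], in which we include all topological types.

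When the characteristic $a$ is generically regular semisimple, the components of the fibre are governed by an abelian symmetry group [Ng]. Otherwise the cameral curve is non-reduced, and the known results concern special fibres.

Branco [Br] determined the components of $h^{-1}(p^2)$ for $SL(2m,\mathbb C)$, $SO(4m,\mathbb C)$ and $Sp(4m,\mathbb C)$ when $p$ defines a smooth curve; see also Chen and Kass [CK]. For $a=0$, Beilinson and Drinfeld [BD, §2.10.3] describe the components of the stack through Jacobson–Morozov reductions. Bozec [Boz], using [BGGH], found the semistable ones for $GL(n,\mathbb C)$, and Seroux [Se] studies the number of semistable components. We claim no priority for $a=0$. For general $G$, Früh [Fr] studies the Higgs bundles whose centralizer has constant dimension.

Here $G$ and $a$ are arbitrary. At a general point of $\Sigma$, the semisimple part of a Higgs field of characteristic $a$ has a fixed Levi subgroup $H$ as centralizer. The nilpotent part lies in a nilpotent orbit $\mathbb O$ of $H$, which we call the *type*. We call $\mathbb O$ *admissible* if near every point of $\Sigma$ there is a local Higgs field of characteristic $a$ and type $\mathbb O$ whose centralizer has constant dimension.

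After the background in Section 1, Section 2 attaches to each admissible type an explicit smooth family $Y_{\mathbb O}\to\Sigma$ of symplectic $G$-varieties. It contains a divisor $\Delta$ whose complement is fibrewise homogeneous. A *positive section* is a $C^\infty$ principal bundle $E$ with a $C^\infty$ section of $E\times^GY_{\mathbb O}$ that meets $\Delta$ transversally, always with positive sign. Sections 3 and 4 deal with stability and complete the proof of the following.

**Theorem A.** *Let $a\in\mathcal A(G)$ be any point, and let $\mathfrak M_a$ be the stack of all Higgs bundles of characteristic $a$.*

- *The irreducible components of $\mathfrak M_a$ are in bijection with the pairs $(\mathbb O,\beta)$, where $\mathbb O$ is an admissible type and $\beta$ is a class of positive sections of $Y_{\mathbb O}$, up to homotopy through positive sections.*
- *A general section in $\beta$ has finitely many reductions to maximal parabolic subgroups from which its Higgs field is generically induced. Their degrees depend only on $\beta$. The component contains a stable (respectively, semistable) Higgs bundle if and only if all these degrees are negative (respectively, non-positive).*
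- *The irreducible components of $h^{-1}(a)$ are in bijection with the pairs $(\mathbb O,\beta)$ for which all these degrees are negative.*

In Branco's fibres, the locus of rank two bundles has $\mathbb O=0$. His strata $A_d$ have $\mathbb O$ regular, and his integer $\bar d$ counts the intersections with $\Delta$. In Section 5 we compute the homotopy classes and the degrees for his symplectic fibres with the exponent $2$ replaced by any $k$.

**Theorem B.** *Suppose that $p=\lambda^{2m}+b_2\lambda^{2m-2}+\dots+b_{2m}$ defines a smooth curve $S$, of genus $g_S=4m^2(g-1)+1$. The irreducible components of the fibre $h^{-1}(p^k)$ for $Sp(2mk,\mathbb C)$ are in bijection with the following data:*

- *integers $c_r\ge0$, for $r\ge1$, with $\sum rc_r=k$;*
- *for each $r$, integers $w_{r,1}\ge\dots\ge w_{r,\lfloor c_r/2\rfloor}\ge0$;*

*such that, for every non-zero integer vector $(i_r)$ with $0\le i_r\le c_r/2$,*
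$$\sum_r\sum_{j\le i_r}w_{r,j}<(g_S-1)\sum_{r,r'}\min(r,r')\,i_r\,(c_{r'}-i_{r'}).$$

For $k=2$ this gives Branco's $g_S$ components. For $k=3$ there are $2g_S$, and for $k=4$ there are $g_S(7g_S-3)/2$.

## 1. General background

### 1.1 Higgs bundles

Put $\delta_G=(g-1)\dim G$. Fix a non-degenerate invariant form $B$ on $\mathfrak g$, rational and positive on cocharacters, and use it to identify rational characters with rational cocharacters. For a representation $V$, write $\mathbb H^i(E(V))$ for the hypercohomology of $\Phi:E(V)\to E(V)\otimes K$.

Let $P=LN$ be a parabolic subgroup. A *reduction* of $(E,\Phi)$ is a reduction $E_P$ with $\Phi\in H^0(E_P(\mathfrak p)\otimes K)$. It has a Levi part $(E_L,\Phi_L)$. Its *slope* is the rational central cocharacter $\nu$ of $L$ with $\langle\chi,\nu\rangle=\deg E_L(\chi)$ for all characters $\chi$. For maximal $P$, its *degree* is $\deg E_P(\mathfrak n)$. Stability means that all these degrees are negative, and semistability that they are non-positive.

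We use three known facts.

1. The stack $\mathfrak M_a$ has pure dimension $\delta_G$, and $h^{-1}(a)$ has pure dimension $\delta_G+\dim Z(G)$ [dCFFM, Theorems B and C].
2. There is a unique reduction, the Harder–Narasimhan reduction, whose Levi part is semistable and whose slope is *strictly dominant*, that is, has positive weights on $\mathfrak n$ [DP].
3. If $(E_L,\Phi_L)$ is semistable or polystable and $Z(L)^\circ$ acts on $V$ by a character $\chi$, then $E_L(V)$ is respectively semistable or polystable, of slope $\langle\chi,\nu\rangle$ [BP].

A strictly polystable Higgs bundle comes from a proper Levi subgroup $L$, and $\delta_L+\dim Z(L)<\delta_G+\dim Z(G)$. Hence **the components of $h^{-1}(a)$ correspond to the components of $\mathfrak M_a$ containing a stable point.**

Suppose $(E,\Phi)$ has a reduction of slope $\nu$ with semistable Levi part. By the third fact, every $\Phi$-invariant line subbundle $M\subset E(V)$ satisfies
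$$\deg M\le\max\{\langle\chi,\nu\rangle:\chi\text{ a weight of }V\}.\tag{1}$$

**Lemma 1.1.** *Let $(E,\Phi)$ have Harder–Narasimhan slope $\nu'$, and consider a reduction of slope $\nu$ with $\|\nu\|\ge\|\nu'\|$. If $\nu$ is strictly dominant, it is the Harder–Narasimhan reduction. If $\nu$ is central in $G$, then $(E,\Phi)$ is semistable.*

*Proof.* In the first case, take an irreducible representation $V_\chi$ whose highest weight is a positive multiple of $\nu$. The reduction gives an invariant line subbundle of $E(V_\chi)$ of degree $\|\chi\|\|\nu\|$. By (1) and the Cauchy–Schwarz inequality, $\nu'$ is conjugate to $\nu$. The line given by the Harder–Narasimhan reduction is then the only invariant one of that degree, so the reductions coincide.

In the second case $\nu$ is the orthogonal projection of $\nu'$ to the centre, so $\nu'=\nu$. ∎

### 1.2 Induced orbits

We recall the basic facts on induction [LS], [Bor]; see also [Ho]. If $y\in\mathfrak p$ has image $y_L\in\mathfrak l$, the centralizers satisfy
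$$\dim\mathfrak g^y\ge\dim\mathfrak l^{y_L}.\tag{2}$$
Equality holds if and only if $[\mathfrak p,y]\supset\mathfrak n$. We then say that $y$ is *induced from $P$*, and in this case $\mathfrak g^y\subset\mathfrak p$. The induced elements of $y_L+\mathfrak n$ form a dense open orbit of $Z_L(y_L)^\circ N$. Each $y$ is induced from only finitely many parabolic subgroups.

A reduction of a Higgs bundle is *inducing* if $\Phi(x)$ is induced from it for general $x$. By (2), it remains inducing when $P$ is enlarged.

## 2. The singular fibre

### 2.1 A symplectic model

Let $\Sigma'$ be the normalization of a component of the reduced cameral curve of $a$, and let $s$ be its tautological section of $\mathfrak t\otimes K$. Let $H$ be the centralizer of a general value of $s$. The cover $\Sigma'\to\Sigma$ is Galois, with group $\Gamma\subset N_G(H)/H$. It is étale over the open set $\Sigma^\circ$ where the centralizer of $s$ equals $H$.

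A *type* is a $\Gamma$-stable nilpotent orbit $\mathbb O=H\cdot e$. It defines a family $\mathcal O\subset\operatorname{Tot}(\mathfrak g\otimes K)$ over $\Sigma^\circ$, with fibres $G\cdot(s+\mathbb O)$ of some dimension $2d$. Every Higgs field of characteristic $a$ lies generically in $\mathcal O$ for exactly one type.

Grade $\mathfrak h=\bigoplus\mathfrak h_j$ by an $\mathfrak{sl}_2$-triple containing $e$. Let $H_0\subset Q$ be the connected subgroups with Lie algebras $\mathfrak h_0\subset\mathfrak h_{\ge0}$. The group $H_0$ has finitely many orbits on $\mathfrak h_2$. Choose a parabolic subgroup $HU$ of $G$ and put
$$X=G\times^{QU}\bigl(s+(\mathfrak h_{\ge2}\oplus\mathfrak u)\otimes K\bigr)\longrightarrow\Sigma'.$$
This family is smooth with irreducible fibres. It maps properly and birationally onto the closure of $\mathcal O'=\mathcal O\times_\Sigma\Sigma'$. Over $\Sigma^\circ$ it is the Jacobson–Morozov resolution $G\times^Q(s+\mathfrak h_{\ge2}\otimes K)$. Part (b) below is a relative version of Panyushev's argument [Pa].

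**Lemma 2.1.**

(a) *Each fibre of $X$ has a dense orbit, whose image in $\mathfrak g$ has dimension $2d$.*

(b) *The Kirillov–Kostant form extends to a relative $K$-valued $2$-form $\omega$ on $X$. It is non-degenerate at $[1,y]$ exactly when $\operatorname{ad}y_2:\mathfrak h_{-1}\to\mathfrak h_1$ is bijective, where $y_2$ is the $\mathfrak h_2$-component of $y$.*

*Proof.* The fibres have dimension $2d=\dim G-\dim\mathfrak h^e$. An element of $s+e+\mathfrak u$ induced from $HU$ has an orbit of this dimension, which proves (a).

Trivialize $K$ locally and restrict the canonical form of $T^*G=G\times\mathfrak g$ to $G\times(s+\mathfrak h_{\ge2}+\mathfrak u)$. It descends to $X$, because $B(y,\cdot)=B(s,\cdot)$ on $\mathfrak h_{\ge0}+\mathfrak u$. Its kernel at $(1,y)$ consists of the vectors $(\eta,[y,\eta])$ with
$$\eta\in(\mathfrak h_{\ge2}+\mathfrak u)^\perp=\mathfrak h_{\ge-1}+\mathfrak u,\qquad[y,\eta]\in\mathfrak h_{\ge2}+\mathfrak u.$$
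Modulo $\mathfrak h_{\ge0}+\mathfrak u$, this is the kernel of $\operatorname{ad}y_2$ on $\mathfrak h_{-1}$. ∎

A *wall* is an $H_0$-orbit of codimension one in $\mathfrak h_2$ on which the condition in (b) holds. Let $Y'\subset X$ be the open set formed by the dense orbits of the fibres and the points over $\Sigma^\circ$ with $y_2$ in a wall. The form $\omega$ is non-degenerate on $Y'$. The complement of $Y'$ in the non-degeneracy locus has codimension at least two.

**Lemma 2.2.** *The action of $\Gamma$ on $\mathcal O'$ extends to $Y'$. The type $\mathbb O$ is admissible if and only if the stabilizer of every $x'\in\Sigma'$ acts trivially on the fibre $Y'_{x'}$.*

*Proof.* Elements of $\Gamma$ have representatives in $N_G(H)$ centralizing the $\mathfrak{sl}_2$-triple, and these give the action over $\Sigma^\circ$. By Lemma 2.1(a) and Zariski's main theorem, the union of the dense orbits is the open subset of the normalization of $\overline{\mathcal O'}$ where orbits have dimension $2d$. So $\Gamma$ acts on it too.

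A local Higgs field of type $\mathbb O$ with constant centralizer dimension lifts to an invariant local section of this union. The stabilizer of $x'$ then fixes a point of the dense orbit. It commutes with $G$, so it acts trivially.

Conversely, if the stabilizers act trivially, then $Y'/\Gamma$ is smooth over $\Sigma$ and pulls back to $Y'$. Its local sections through the dense orbits give the required Higgs fields. ∎

For admissible $\mathbb O$, put $Y=Y_{\mathbb O}=Y'/\Gamma$. Let $\Delta\subset Y$ be the divisor coming from the walls. It is smooth over $\Sigma^\circ$.

**Example.** The regular orbit is always admissible, by the Kostant section, but the zero orbit need not be. Take $G=Sp(4,\mathbb C)$ and characteristic polynomial $\lambda^2(\lambda^2-q)$. A Higgs field of type $0$ with constant centralizer dimension is a symmetric tensor of constant rank two. Up to a unit, $q$ is then the square of the symplectic form restricted to its image. So the zero orbit is not admissible if $q$ has a zero of odd order.

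### 2.2 Irreducible components

Let $\mathcal Y\to\Sigma$ be a smooth quasi-projective family of $G$-varieties whose general fibre has a dense orbit. Let $\operatorname{Sect}(\mathcal Y)$ be the stack of holomorphic pairs $(E,\sigma)$, where $\sigma$ is a section of $E\times^G\mathcal Y$ lying generically in that orbit. Write $T_\sigma$ for the pullback of the relative tangent bundle.

**Lemma 2.3.** *The stack $\operatorname{Sect}(\mathcal Y)$ is smooth, of dimension $\delta_G+\chi(T_\sigma)$ at $(E,\sigma)$. A general section avoids any given closed invariant subset of codimension at least two, and is transverse to any given reduced invariant divisor.*

*Proof.* The deformation complex $E(\mathfrak g)\to T_\sigma$ has torsion cokernel. Its $\mathbb H^2$ therefore vanishes, also after twisting by $\mathcal O(-x)$. So the stack is smooth of the stated dimension, and the evaluation map $\operatorname{Sect}(\mathcal Y)\times\Sigma\to[\mathcal Y/G]$ is smooth. The rest follows by counting dimensions and by generic smoothness. ∎

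**Proposition 2.4.** *The irreducible components of $\mathfrak M_a$ are in bijection with the connected components of the stacks $\operatorname{Sect}(Y_{\mathbb O})$, for $\mathbb O$ admissible.*

*Proof.* For any type, choose an equivariant resolution of $\overline{\mathcal O}$, and let $\mathcal Y$ be the locus where it is smooth over $\Sigma$. Every Higgs bundle of this type lifts uniquely to a point of $\operatorname{Sect}(\mathcal Y)$. Thus $\mathfrak M_a$ is the disjoint union of the images of countably many connected smooth stacks. Its irreducible components correspond to those of dimension $\delta_G$.

By properness, the birational map $\psi:\mathcal Y\times_\Sigma\Sigma'\dashrightarrow X$ is defined outside codimension two. Hence $\omega$ is regular on $\mathcal Y$, and the divisor $D$ of $\omega^d$ is effective. We have $\deg T_\sigma=d(2g-2)-\deg\sigma^*D$, so
$$\dim_{(E,\sigma)}\operatorname{Sect}(\mathcal Y)=\delta_G-\deg\sigma^*D.$$
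This equals $\delta_G$ exactly when $\sigma$ avoids $D$.

Away from $D$, the map $\psi$ is étale where defined, because it preserves $\omega$. Being birational, it is an open immersion there. Delete from $\mathcal Y\setminus D$ a closed invariant subset of codimension at least two, so that the pullback of the remaining open set $\mathcal U$ embeds $\Gamma$-equivariantly in $Y'$.

By Lemma 2.3, a general section in a component of dimension $\delta_G$ lies in $\mathcal U$. In particular $\mathcal U$ meets every fibre. Lemma 2.2 then shows that $\mathbb O$ is admissible, and the section belongs to $\operatorname{Sect}(Y)$.

Conversely, $\omega$ is non-degenerate on $Y$. So $\operatorname{Sect}(Y)$ has pure dimension $\delta_G$, and it maps injectively to $\mathfrak M_a$. ∎

### 2.3 Homotopy classes

We call a point where a section meets $\Delta$ a *crossing*. A general holomorphic section is positive by Lemma 2.3.

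**Proposition 2.5.** *Forgetting the holomorphic structure identifies $\pi_0\operatorname{Sect}(Y)$ with the set of homotopy classes of positive sections.*

*Proof.* The transverse sections form a connected open subset of each component, so the map is well defined.

Let $(E,\sigma)$ be positive. Near a crossing $z=0$, trivialize $E$ and choose fibre coordinates $(u,v)$ with $\Delta=\{u=0\}$. Positivity means $|u_z(0)|>|u_{\bar z}(0)|$. Using a cut-off function on a small disc, interpolate linearly between $\sigma$ and $(u_z(0)z,v(0))$. The inequality ensures that no new crossing appears. So we may assume that $\sigma$ is holomorphic near its crossings in these trivializations.

The condition $\bar\partial_E\sigma=0$ is pointwise affine in the $\bar\partial$-operator on $E$. It has local solutions near the crossings by construction. It has local solutions elsewhere because $\mathfrak g\to T_{Y/\Sigma}$ is surjective there. By a partition of unity, the global solutions form a non-empty affine space. Every $\bar\partial$-operator on a curve is integrable, so the map is surjective.

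For injectivity, apply the same construction on $\Sigma\times[0,1]$ to a homotopy between two holomorphic sections, using holomorphic trivializations at the ends. At the ends, the interpolation keeps the sections holomorphic near the crossings. We obtain a path of holomorphic sections joining the given ones. ∎

The element $s+e$ is induced from $P$ if and only if $P\supset Z(H)^\circ$ and $e$ is induced from $P\cap H$. This condition does not depend on the point of $\Sigma^\circ$. Hence the pairs $(y,P)$ with $y\in\mathcal O$ induced from $P$ form a finite étale cover $\mathcal I\to\mathcal O$. The inducing reductions of a section are its lifts to $\mathcal I$ over a cofinite subset of $\Sigma$. This description also makes sense for positive sections.

**Lemma 2.6.** *The inducing reductions of a general positive section extend over $\Sigma$, and their degrees depend only on its homotopy class.*

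*Proof.* Let $\hat Y\to Y$ be the normalization in $\mathcal I$. It is branched at most along the smooth divisor $Y\setminus\mathcal O$, which every positive section meets transversally. Therefore each lift extends through the unramified locus of $\hat Y$, and it deforms uniquely along a homotopy. The map $(y,P)\mapsto P$ is regular on $\hat Y$ outside complex codimension two. General sections and general homotopies avoid the image of this set. ∎

## 3. Extensions of Higgs bundles

We now construct inducing extensions of $L$-Higgs bundles, first topologically and then holomorphically.

### 3.1 Meridians

Fix $y_L\in\mathfrak l$, and let $\Pi$ be the fundamental group of the set of induced elements in $y_L+\mathfrak n$. A *meridian* is a small positive loop around one of the hypersurfaces $C$ in the complement of this set. The abelianization of $\Pi$ is free on these hypersurfaces. By the Zariski–Lefschetz theorem, a general line gives meridians generating $\Pi$, with $\deg C$ of them around each $C$.

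**Lemma 3.1.** *If meridians $t_1,\dots,t_l$ generate $\Pi$, then every element of $t_1\cdots t_l[\Pi,\Pi]$ is a product $t_1'\cdots t_l'$ with $t_j'$ conjugate to $t_j$.*

*Proof.* Let $H$ be the centralizer of the semisimple part of $y_L$. The isomorphism
$$y_L+\mathfrak n\cong N\times^{N\cap H}\bigl(y_L+(\mathfrak n\cap\mathfrak h)\bigr)\tag{3}$$
respects induced elements. So $\Pi$ is a product over the simple factors of $\mathfrak h$, and each meridian lies in one factor. We may therefore assume that $G=H$ is simple and adjoint and that $y_L$ is nilpotent. Let $e$ be an induced element.

The induced elements form an orbit of the connected group $Z_L(y_L)^\circ N$, which contains $Z_H(e)^\circ$. Hence $\Pi$ is a central extension of a subgroup $\bar\Pi$ of $\pi_0Z_H(e)$. The latter group is abelian or $S_3$, except that it is $S_4$ for the orbit $F_4(a_3)$ and $S_5$ for $E_8(a_7)$ [CM, §§6.1, 8.4].

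In these two cases meridians map to transpositions. Indeed, $H\times^P(L\cdot y_L+\mathfrak n)$ is symplectic. As in Proposition 2.4, its rational map to the Jacobson–Morozov resolution is étale in codimension one, so a meridian maps to a meridian of a wall. The spaces $\mathfrak h_2$ are $\mathbb C^2\otimes\operatorname{Sym}^2\mathbb C^3$ and $\mathbb C^4\otimes\Lambda^2\mathbb C^5$. A general vector determines four or five points, permuted by the component group [WY]. The only wall lies in the discriminant, where two of these points collide simply.

Suppose $\bar\Pi$ is abelian. Commutators in $\Pi$ are then central, so each $u\mapsto[u,t_j]$ is a homomorphism. The images generate $[\Pi,\Pi]$, and the assertion follows.

Otherwise $\bar\Pi$ is $S_3$, or is one of $S_3\times S_2$, $S_4$, $S_5$ generated by transpositions. The assertion holds in $\bar\Pi$. For $S_3$ and $S_3\times S_2$, the class of a transposition of $S_3$ is a whole coset of the commutator subgroup. For $S_n$, at least $n-1$ transpositions are needed to generate, and any permutation of the right parity is a product of that many.

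The remaining error lies in $[\Pi,\Pi]\cap\ker(\Pi\to\bar\Pi)$, a quotient of the Schur multiplier of $\bar\Pi$. The multiplier is trivial for $S_3$. In the other cases it has order two, and its image is generated by the commutator of lifts of any two disjoint transpositions. Conjugating one factor by such a lift removes the error. ∎

### 3.2 An inducing extension

Let $\mathcal Z$ be a connected component of one of the stacks $\operatorname{Sect}(Y_L)$ of Section 2 for the group $L$. Suppose that it contains a semistable $(E_L,\Phi_L)$ whose slope $\nu$ has non-negative weights on $\mathfrak n$. Let $q:\mathbb V\to\Sigma$ be the total space of $E_L(\mathfrak n)\otimes K$. Every line bundle on $\mathbb V$ is pulled back from $\Sigma$.

**Lemma 3.2.** *Let $M$ be a line bundle on $\Sigma$, and let $v:q^*M\to q^*E_L(V)$ be non-zero, of degree $k$ along the fibres. Suppose that its restriction to a general fibre $\mathbb V_x$ is semi-invariant under $Z_L(\Phi_L(x))^\circ$. Then*
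$$\deg M+k(2g-2)\le\max\{\langle\chi,\nu\rangle:\chi\text{ a weight of }V\}.$$

*Proof.* The top homogeneous part of $v$ is a non-zero map $M\otimes K^k\to E_L(\operatorname{Sym}^k\mathfrak n^*\otimes V)$. Since $\Phi_L(x)$ lies in its own centralizer, the image spans an invariant line. Apply (1), noting that $\nu$ has non-positive weights on $\mathfrak n^*$. ∎

**Proposition 3.3.** *There is a $G$-Higgs bundle with an inducing reduction to $P$ whose Levi part lies in $\mathcal Z$, and which has the following property. For every inducing reduction $E_{P'}$ and every dominant character $\chi$ of $P'$,*
$$\deg E_{P'}(\chi)\le\|\chi\|\,\|\nu\|.$$

*Proof.* Choose a small cofinite set $\Sigma^*\subsetneq\Sigma$. Let $\mathbb V^*\subset\mathbb V|_{\Sigma^*}$ consist of the $\xi$ for which $\Phi_L+\xi$ is induced from $P$. By (3), the pair $(\mathbb V,\mathbb V^*)$ is locally trivial over $\Sigma^*$. Its fibre has fundamental group $\Pi$.

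The cover $\mathcal I$ pulls back to $\mathbb V^*$. Each of its finitely many sections gives a rational map from $\mathbb V$ to a flag bundle. Let $\mathbb B\subset\mathbb V$ be the union of their indeterminacy loci, which has codimension at least two.

Let $\mathbb D_i\subset\mathbb V$ be the closures of the hypersurfaces in $\mathbb V|_{\Sigma^*}\setminus\mathbb V^*$, and let $k_i$ be their degrees along the fibres. Apply Lemma 3.2 to the equation of $\mathbb D_i$, with $V$ trivial. It shows that every section of $\mathbb V$ has intersection number at least
$$k_i(2g-2)\ge2k_i\tag{4}$$
with $\mathbb D_i$.

*Step 1: a smooth section.* Choose general holomorphic germs at the points of $\Sigma\setminus\Sigma^*$, and extend them to a general $C^\infty$ section $\xi$. Over $\Sigma^*$, it leaves $\mathbb V^*$ only at transverse intersections with the $\mathbb D_i$, of either sign.

Fix a small disc in $\Sigma^*$. Monodromy permutes transitively the hypersurfaces $C$ making up a fibre of $\mathbb D_i$. By dragging the intersection points along suitable paths, we can move them all into the disc, each onto whichever of these hypersurfaces we choose. By (4), we can arrange that the boundary loop $o\in\Pi$ has linking number at least $2\deg C$ with every $C$.

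Let $t_1,\dots,t_l$ be the meridians on a general line. Lemma 3.1 gives
$$o=(t_1\cdots t_l)(t_1'\cdots t_l')\,t_1''\cdots t_{l'}'',$$
where all the factors are meridians. We refill the disc according to this product, making $\xi$ holomorphic near its intersections with the $\mathbb D_i$ and keeping it away from $\mathbb B$. Since the $t_j$ generate $\Pi$, the map
$$\xi_*:\pi_1(\xi^{-1}\mathbb V^*)\longrightarrow\pi_1(\mathbb V^*)\tag{5}$$
is now surjective.

*Step 2: a holomorphic structure.* Put $\Phi=\Phi_L+\xi$ on $E_L\times^LP$. The form $\bar\partial\Phi=\bar\partial\xi$ takes values in $\mathfrak n$ and has compact support in $\xi^{-1}\mathbb V^*$. On that set, $\operatorname{ad}\Phi$ has constant rank on $\mathfrak p$ and its image contains $\mathfrak n$. So there is a $\mathfrak p$-valued $(0,1)$-form $\alpha$, with the same support, such that $\bar\partial\Phi+[\alpha,\Phi]=0$.

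The operator $\bar\partial+\alpha$ gives a Higgs bundle with an inducing reduction to $P$. The Levi component of $\alpha$ satisfies $[\alpha_L,\Phi_L]=0$. Hence $(\bar\partial+t\alpha_L,\Phi_L)$ is a path in $\operatorname{Sect}(Y_L)$, and the Levi part lies in $\mathcal Z$.

*Step 3: the degree bound.* An inducing reduction $E_{P'}$ lifts $\xi$ to $\mathcal I$. Because (5) is surjective, this lift comes from a section of $\mathcal I$ over all of $\mathbb V^*$. Such a section is equivariant under the connected groups $Z_L(\Phi_L(x))^\circ$.

Taking the highest weight line in $V_\chi$, we obtain a map $v:q^*M\to q^*E_L(V_\chi)$ that does not vanish outside $\mathbb B$. On a general fibre its coordinates have no common factor, so it is semi-invariant. Since $\xi$ avoids $\mathbb B$, the line bundle $E_{P'}(\chi)$ is smoothly isomorphic to $M$. Lemma 3.2 gives $\deg M\le\|\chi\|\|\nu\|$. ∎

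## 4. Stability

### 4.1 Strictly semistable components

The following estimate plays the role of Crawley-Boevey's bound on null cones for quivers [CB].

**Lemma 4.1.** *Suppose that a general point of a component of $\mathfrak M_a$ is semistable. Then each of its reductions with slope central in $G$ satisfies $\mathbb H^2(E_L(\mathfrak n))=0$.*

*Proof.* We may assume that $G$ is adjoint. Let $z$ be the associated polystable Higgs bundle, with reductive automorphism group $R$.

It suffices to show that $\mathfrak r$ is abelian. Indeed, degenerating the Levi part to a polystable one realizes $z$ with $Z(L)^\circ\subset R$. If $\mathfrak r$ is abelian, then $\mathbb H^0(E_L(\mathfrak n^*))$ vanishes at $z$. Semicontinuity and Serre duality give the assertion.

Suppose that $\mathfrak r'=[\mathfrak r,\mathfrak r]$ has rank $\rho>0$. We show that the Higgs bundles lying over such points $z$ form a locus of dimension less than $\delta_G$.

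The point $z$ comes from a stable Higgs bundle for a Levi subgroup $L_0$, and $T=Z(L_0)^\circ$ is a maximal torus of $R$. The Hitchin fibres of $L_0$ have dimension $n_0=\delta_{L_0}+\dim T$. Twist $z$ by $T$-bundles of degree zero. A given weight of $T$ in $\mathfrak g$ occurs in $\mathfrak r$ for only finitely many values of the corresponding twisting line bundle, since a semistable Higgs bundle has finitely many Jordan–Hölder factors. Thus the points $z$ in question form a set of dimension at most $n_0-g\rho$.

Put $W=\mathbb H^1(E(\mathfrak g))$ at $z$. It is a symplectic representation of $R$, with moment map $\mu$, and $\frac12\dim W-\dim\mathfrak r=\delta_G$. The formal neighbourhood of $z$ in the Higgs stack is that of the origin in $[\mu^{-1}(0)/R]$ [Si, Theorem 10.4]. The Higgs bundles over $z$ correspond to the null cone.

By [He], the null cone of $W$ is a finite union of sets $R\cdot W^\lambda$. Here $\lambda$ is a rational cocharacter of $T$, which grades $W$ and $\mathfrak r$. The set $W^\lambda$ is open in $W_{\ge1}$ and invariant under the parabolic subgroup with Lie algebra $\mathfrak r_{\ge0}$. For $w\in W^\lambda$, the stabilizer in $\mathfrak r$ of the weight-one component $w_1$ lies in $\mathfrak r_{\ge0}$.

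The image of $d\mu_{w_1}$ is the annihilator of that stabilizer. Hence $d\mu_{w_1}$, and therefore $d\mu_w$, maps $W_{\ge1}$ onto $(\mathfrak r^*)_{\ge2}$. The corresponding part of the stack over $z$ has dimension at most
$$\dim W_{\ge1}-\dim\mathfrak r_{\ge2}-\dim\mathfrak r_{\ge0}
=\delta_G-\tfrac12\dim W_{(-1,1)}+\dim\mathfrak r_{(0,2)}.\tag{6}$$

Put $m=\dim\mathfrak r'_{(-1,1)}\ge\rho$. The polystable Higgs bundle $E(\mathfrak g)$ has $\mathfrak r\otimes\mathcal O_\Sigma$ as a summand, so $W$ contains $\mathfrak r^{\oplus2g}$. Also $\dim W^T=2n_0$. Therefore
$$\tfrac12\dim W_{(-1,1)}\ge n_0+g(m-\rho).$$

Take a general $y\in\mathfrak r_{[1,2)}$. There are finitely many nilpotent orbits, so $\mathfrak r_{[1,2)}\subset[\mathfrak r,y]=(\mathfrak r^y)^\perp$. It follows that $\operatorname{ad}y$ injects $\mathfrak r_{(-2,-1]}$ into $\mathfrak r'_{(-1,1)}$. Together with $\dim\mathfrak r_{(0,1)}\le m/2$, this gives $\dim\mathfrak r_{(0,2)}\le3m/2$.

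Adding $n_0-g\rho$ to (6), the total dimension is at most $\delta_G-(g-\frac32)m<\delta_G$. ∎

### 4.2 The stability criterion

Let $\mathfrak E_P$ be the stack of $P$-Higgs bundles of characteristic $a$ satisfying three conditions: the Levi part is semistable, the slope is strictly dominant or central in $G$, and $\mathbb H^2(E_L(\mathfrak n))=0$. The last condition is automatic for strictly dominant slope.

Filter $N$ by its central series. At each step, lifting a Higgs bundle is unobstructed, and the lifts form an affine space modulo a vector group. Thus $\mathfrak E_P$ is smooth over the stack of its Levi parts, with irreducible fibres of dimension $(2g-2)\dim N$. It has pure dimension $\delta_G$, and each component is the preimage of a component of a Hitchin fibre for $L$.

In particular, suppose that a general point of a component $Z\subset\mathfrak M_a$ has a reduction in $\mathfrak E_P$. Comparing dimensions shows that $Z$ is dominated by a component of $\mathfrak E_P$.

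**Proposition 4.2.** *A general point of every component of $\mathfrak E_P$ is inducing.*

*Proof.* We use induction on $\dim G$. Take $P$ standard, and let $\nu$ be the slope of the component.

Suppose first that $\nu$ is greater than $1$ on some simple root. Let $P_1=L_1N_1\supset P$ be the corresponding maximal parabolic subgroup. By induction, the reduction of the $L_1$-part to $P\cap L_1$ is generically inducing.

All weights of $\nu$ on $\mathfrak n_1$ exceed $1$, so $\mathbb H^2(E_P(\mathfrak n_1)(-x))=0$. With the $L_1$-part fixed, evaluation at $x$ is therefore a smooth map to $[(\Phi_{L_1}(x)+\mathfrak n_1)/N_1]$. Its image contains induced elements. Taking $x$ general and applying (2) twice proves the assertion in this case.

Only finitely many slopes with a given central part remain, and we treat them by descending induction on $\|\nu\|$. Let $\mathcal Z\subset\operatorname{Sect}(Y_L)$ correspond to our component. Consider the stack of inducing $P$-Higgs bundles with Levi part in $\mathcal Z$. By Lemma 2.3, applied to $G\times^P(Y_L\times_\Sigma(\mathfrak n\otimes K))$, it is smooth of dimension $\delta_L+(2g-2)\dim N=\delta_G$.

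Let $\mathcal T$ be its connected component containing the point $t_0$ of Proposition 3.3. The map $\mathcal T\to\mathfrak M_a$ is representable with finite fibres, so it dominates a component. Let $P'$ and $\nu'$ be the Harder–Narasimhan parabolic subgroup and slope of a general point of $\mathcal T$.

Suppose $\|\nu'\|>\|\nu\|$. By the cases already proved, the Harder–Narasimhan reduction is inducing. Specialize it along a curve to $t_0$. The generic centralizer dimension of $\Phi$ is constant on $\mathcal T$, whereas that of a Levi part can only increase. By (2), the limiting reduction is still inducing.

Let $\chi$ be a character of $P'$ that is a positive multiple of $\nu'$. The degree of the line subbundle $E_{P'}(\chi)\subset E(V_\chi)$ can only increase in the limit. So at $t_0$ it is at least $\|\chi\|\|\nu'\|>\|\chi\|\|\nu\|$, contradicting Proposition 3.3.

Hence $\|\nu'\|\le\|\nu\|$, and Lemma 1.1 applies to a general point of $\mathcal T$. If $\nu$ is strictly dominant, its reduction to $P$ is the Harder–Narasimhan reduction. If $\nu$ is central, the point and its Levi part are semistable, and Lemma 4.1 applies. In both cases it lies in $\mathfrak E_P$. Since $\dim\mathcal T=\delta_G$, these points are dense in our component. ∎

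*Proof of Theorem A.* The first assertion is Propositions 2.4 and 2.5. The degrees depend only on $\beta$ by Lemma 2.6, and the inequalities are clearly necessary.

Suppose that a general point of a component is not stable. If it is unstable, its Harder–Narasimhan reduction lies in some $\mathfrak E_P$ with $P\ne G$. If it is strictly semistable, it has a reduction of central slope in such a stack, by Lemma 4.1. By Proposition 4.2, the reduction can be taken to be inducing. Enlarging $P$ to a maximal parabolic subgroup gives an inducing reduction of positive degree in the first case and of degree zero in the second.

This proves the second assertion. The third follows from Section 1.1. ∎

## 5. The group $Sp(2mk,\mathbb C)$

We keep the notation of Theorem B. Here $H=GL(k,\mathbb C)^m$. Since $S$ is connected, a type is a single partition $\ell_1\ge\ell_2\ge\cdots$ of $k$. Put $c_r=\ell_r-\ell_{r+1}$.

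Let $V_0$ be the orthogonal sum of the Higgs bundles in the symplectic Hitchin sections over the polynomials $p^{\ell_t}$. Its centralizer in $\mathfrak{gl}$ has constant dimension $2m\sum_{t,t'}\min(\ell_t,\ell_{t'})$. Since $\mathfrak{sp}$ is a direct summand of $\mathfrak{gl}$, semicontinuity shows that the centralizer in $\mathfrak{sp}$ also has constant dimension. So every type is admissible.

### 5.1 Walls and inducing reductions

Let $e\in\mathfrak{gl}_k$ have Jordan type $\ell$. For $0\le\mathbf i\le\mathbf c$, put $\mu_t=\sum_{r\ge t}i_r$. Let $F_{\mathbf i}$ be the sum over $t$ of the invariant subspace of dimension $\mu_t$ in the $t$-th Jordan block. Induction in $\mathfrak{gl}_k$ adds partitions, and centralizers are connected. Hence the parabolic subgroups inducing $e$ are the stabilizers of chains of these subspaces with $\mathbf i$ increasing.

A maximal chain gives a symplectic resolution $T^*(GL_k/P)$ of the orbit closure. As in Proposition 2.4, it agrees outside codimension two with our model. Write $\epsilon_r$ for the coordinate vectors. For $r\ge r'$, the element $e$ induces an isomorphism
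$$F_{\mathbf i+\epsilon_r+\epsilon_{r'}}/F_{\mathbf i+\epsilon_r}\longrightarrow F_{\mathbf i+\epsilon_{r'}}/F_{\mathbf i}.\tag{7}$$
For a chain through $\mathbf i$, $\mathbf i+\epsilon_r$ and $\mathbf i+\epsilon_r+\epsilon_{r'}$, this is an $r\times r'$ block of a matrix in $\mathfrak n$, mapped onto its image.

If $r>r'$, the block drops rank only in codimension at least two, so (7) remains an isomorphism generically along every wall. If $r=r'$, its determinant vanishes simply on one wall. The isomorphisms for unequal indices show that this wall depends only on $(r,j)$, where $j=i_r+1$. For a chain in which $r$ is non-increasing, an element of $\mathfrak n$ is induced exactly when all consecutive blocks are injective. Thus the $(r,j)$ with $0<j<c_r$ are all the walls.

For a symplectic Higgs bundle, summing over all eigenvalues gives subbundles $F_{\mathbf i}$ with $F_{\mathbf i}^\perp=F_{\mathbf c-\mathbf i}$. The involution $\lambda\mapsto-\lambda$ exchanges the walls $(r,j)$ and $(r,c_r-j)$. So the components of $\Delta$ are indexed by the pairs $(r,j)$ with $1\le j\le c_r/2$. Let $n_{r,j}$ be the corresponding numbers of crossings.

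The inducing maximal reductions are the isotropic subbundles $F_{\mathbf i}$ with $0\ne\mathbf i\le\mathbf c-\mathbf i$. The degree of such a reduction is a positive multiple of $\deg F_{\mathbf i}$.

### 5.2 The fibre

**Lemma 5.1.** *For each choice of $n_{r,j}\ge0$ there is exactly one homotopy class of positive sections.*

*Proof.* The centralizer $J$ of a point of $\mathcal O$ is connected. We can therefore glue discs with prescribed crossings into $V_0$, which proves existence.

After a homotopy, two sections with the same crossing numbers are isomorphic near their crossings and near $\Sigma\setminus\Sigma^\circ$. Since $J$ is connected, the isomorphism extends outside one further disc. So the sections differ by regluing that disc along a loop in $J$.

The group $\pi_1(J)$ is generated by the scalar loops on single Jordan blocks, acting inversely on the dual blocks. Move the eigenvalue of such a block along $S$ until it is near a fixed point of the involution. There $\lambda$ is a coordinate on $S$, and our Higgs bundle is locally $V_0$. On the relevant local summand, the loop is represented by the symplectic automorphism
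$$(\Phi-\varepsilon)(\Phi+\varepsilon)^{-1}.$$
This is defined except at the point where $\pm\varepsilon$ are eigenvalues. We may therefore reglue along a fixed larger circle and let $\varepsilon\to0$. The automorphism tends to the identity, so the class is unchanged. ∎

*Proof of Theorem B.* The $t$-th summand of $V_0$ is the direct image of $\mathcal O_{\ell_tS}\otimes K^{m\ell_t-1/2}$. In it, $F_{\mathbf i}$ is generated by $p^{\ell_t-\mu_t}$. Thus, for $V_0$,
$$\deg F_{\mathbf i}=-(g_S-1)\sum_t\mu_t(\ell_t-\mu_t)
=-(g_S-1)\sum_{r,r'}\min(r,r')\,i_r(c_{r'}-i_{r'}).$$

Let $f(\mathbf i)$ be the amount by which $\deg F_{\mathbf i}$ exceeds this value at a general point of a component. Away from its crossings, that point is locally isomorphic to $V_0$. Take determinants in (7), with $p(\Phi)$ in place of $e$. The mixed second differences of $f$ vanish. Each crossing of type $(r,j)$ contributes $-1$ to the second difference in direction $r$ at $i_r=j$, and another $-1$ at $i_r=c_r-j$.

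We also have $f(0)=0$ and $f(\mathbf i)=f(\mathbf c-\mathbf i)$. For $\mathbf i\le\mathbf c/2$, these relations give
$$f(\mathbf i)=\sum_{r,j}\min(i_r,j)\,n_{r,j}=\sum_r\sum_{j\le i_r}w_{r,j},
\qquad w_{r,j}=\sum_{j'\ge j}n_{r,j'}.$$
The theorem now follows from Lemma 5.1 and Theorem A. ∎

## 6. Further questions

Theorem A reduces the enumeration of components to a problem in the topology of surfaces. We have not obtained a closed formula for their number for every $G$ and $a$. When the centralizer $J$ is disconnected, the problem involves braid group orbits of branched covers with monodromy in $\pi_0(J)$. Our arguments also concern only the reduced fibre, and do not give the multiplicities of its components.
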